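\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teo*}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{question}[teo]{Question}
\newtheorem*{conventions}{Conventions}

\def\OO{\mathscr O}
\def\II{\mathscr I}
\def\JJ{\mathscr J}
\def\HH{\mathscr H}
\def\CC{\mathcal C}
\def\ZZ{\mathcal Z}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\ra{\rightarrow}
\def\surj{\twoheadrightarrow}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
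\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Kos}{Kos}

\title{Flattening by embedded points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a family of subschemes of a smooth projective variety which is flat
away from a locus of smaller fibre dimension. We show that it can be made flat
by adding lower dimensional components, with no modification of the base, if
and only if its class in $K$-theory extends across such a locus. Over a regular
base this is always the case. Hence every family of reduced cycles over a
smooth quasi-projective variety lifts to the Hilbert scheme, and so does any
family of effective cycles after adding complete intersections. For a reduced
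curve $C$ in a threefold, we determine all the infinitesimal motions of $C$
which are induced by the Hilbert scheme along the Quot schemes
$\Quot_n(\II_C)$. They are characterized by the vanishing of residues, and the
answer depends on the field of definition of the singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a curve in a smooth projective threefold $Y$. The Quot scheme
\[
Q^n_C=\Quot_n(\II_C)\subset \Hilb Y
\]
parametrizes the subschemes $Z$ obtained by adding $n$ points to $C$, isolated
or embedded. Ricolfi \cite{Ric1} computed its weighted Euler characteristic
when $C$ is smooth. The contribution of $C$ to the Donaldson--Thomas invariants
of $Y$ also involves the directions in which $Z$ can leave $Q^n_C$, and the last
page of \cite{Ric1} suggests that, for smooth $C$, these are just the
deformations of $C$. This was carried out in \cite{Ric2}. For singular curves the
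description fails, as is pointed out in \cite{Ric1}: embedded points allow
motions of the cycle of $C$ which are not flat deformations of $C$.

One is thus led to a basic question on the Hilbert--Chow morphism. \emph{Which
families of cycles come from flat families, if arbitrary lower dimensional
components are allowed?} We answer it for generically flat families, in every
dimension.

\subsection{Main result}
Let $S$ be a quasi-projective scheme over an infinite field, or the spectrum of
a Noetherian local ring. Let $X\ra S$ be smooth and projective, of pure relative
dimension $d$. A closed subset $B\subset X$ has \emph{relative codimension at
least $c$} if $\dim B_s\leq d-c$ for all $s\in S$.

Fix $0<p<d$, and call $B$ \emph{small} if it has relative codimension at least
$p+1$. Let $\CC\subset X$ be a closed subscheme of relative codimension at least
$p$. It is \emph{generically flat} if it is flat over $S$ outside a small closed
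subset. A \emph{flat model} of $\CC$ is a closed subscheme
\[
\CC\subset \ZZ\subset X,
\]
flat over $S$, which equals $\CC$ outside a small closed subset. For a family of
curves, this means that each fibre is changed at finitely many points only. The
following is proved in \S\,\ref{sec:main}.

\begin{teo*}
A generically flat family $\CC\subset X$ has a flat model if and only if there
is a small closed subset $B$, outside which $\CC$ is flat, such that
\begin{equation}\label{crit}
[\OO_{\CC\setminus B}]\in \operatorname{im}\bigl(K_0(X)\ra K_0(X\setminus B)\bigr).
\end{equation}
In particular, if $S$ is regular, every generically flat family has a flat model.
\end{teo*}

Over a regular curve one obtains a flat family by taking a closure. Over a base
of higher dimension the classical remedy is to blow up $S$, by the flattening
theorems of Raynaud--Gruson \cite{RG} and Hironaka \cite{Hir}. The theorem shows
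that, for generically flat families, one can leave a regular base untouched and
enlarge the fibres instead. For instance, consider the lines
\[
\{x_2=x_3=x_4=0\},\qquad \{x_1=0,\ x_3=s_1,\ x_4=s_2\}
\]
in $\mathbb A^4\subset\mathbb P^4$, with $s\in\mathbb A^2$. The flat limit of
their union at $s=0$ has an embedded point which records the direction of
approach. So the rational map $\mathbb A^2\dashrightarrow\Hilb\mathbb P^4$ is not
a morphism. After adding suitable points to all the fibres, it is.

The proof has two steps. We first extend $\OO_\CC$ as a flat quotient of
$\OO_X\oplus Q$, where $Q$ has small support. This uses the extension theorem
of Thomason and Trobaugh \cite{TT}, and the method of killing the homology of a
perfect complex by Koszul complexes, which we borrow from Roberts--Srinivas
\cite{RS} and Foxby--Halvorsen \cite{FH}. The resulting sheaf may need many
generators. The second step embeds a twist of it in the structure sheaf of a
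flat family, by an explicit construction.

\subsection{Applications}
Let $Y$ be a smooth projective complex variety.

\subsubsection{Lifting families of cycles}
Let $S$ be a smooth quasi-projective variety. We show in Theorem \ref{thm:cycles}
that every morphism from $S$ to the Chow variety of $Y$ whose values are reduced
cycles lifts to a morphism
\[
S\ra \Hilb Y.
\]
The lift is defined on all of $S$. For cycles with multiplicities such a lift
need not exist, but it does after adding families of complete intersections.

\subsubsection{Singular curves in threefolds}
Let $\dim Y=3$ and let $C\subset Y$ be a reduced curve. To an infinitesimal
deformation of $C$, of any order, defined away from finitely many points, we
attach an explicit residue at each of these points. By Theorem \ref{thm:res},
the deformation is induced by a flat deformation of some $Z\in Q^n_C$, for some
$n$, exactly when the residues vanish.

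At first order, the residues are those which define the tangent space to the
group of cycles in the work of Green and Griffiths \cite{GG}. Their relation to
negative $K$-theory is due to Dribus, Hoffman and Yang \cite{DHY}, and Yang
\cite{Yang} studied the map from tangent vectors of the Hilbert scheme to local
cohomology. What is new here is that the vanishing of the residues
\emph{produces} a subscheme and a flat deformation of it.

The residues involve differentials over $\mathbb Q$, and this has a concrete
effect. Five concurrent lines in $\mathbb P^3$ have two moduli $(\alpha,\beta)$.
In \S\,\ref{sec:lines} we exhibit a two-dimensional space of first order motions
of such a curve, depending algebraically on the moduli, in which the motions
induced by Hilbert schemes form a subspace of dimension
\[
2-\trdeg_{\mathbb Q}\mathbb Q(\alpha,\beta).
\]
So having a flat model is not a constructible condition. This is in contrast with
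Koll\'ar's $K$-flatness \cite{Kol2}, a notion intermediate between flat families
and families of cycles, which is represented by schemes of finite type.

\begin{conventions}
In \S\S\,\ref{sec:ci}--\ref{sec:main} the morphism $X\ra S$ is as above, and
$\OO(1)$ is a line bundle on $X$, very ample over the ground field or over the
local ring. From \S\,\ref{sec:cycles} on we work over $\mathbb C$. The group $K_0$
is that of perfect complexes. We write $\HH^i$ for cohomology sheaves,
$P^\vee$ for the derived dual of a perfect complex, and $\fib$ for $\cone[-1]$.
A sheaf on $X$ is called \emph{flat} if it is flat over $S$.
\end{conventions}

\section{Complete intersections}\label{sec:ci}

\subsection{Ingredients in the proof}
We use the following standard facts.
\begin{itemize}
\item[(P1)] A flat coherent sheaf on an open subset of $X$ is perfect. Indeed,
its high syzygies are flat and locally free on the fibres.
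\item[(P2)] A perfect complex $P$ is locally represented by finite free modules
in degrees $[-c,0]$ if and only if $\HH^i(P)=0$ for $i>0$ and $\HH^i(P^\vee)=0$
for $i>c$. We then say that $P$ has \emph{amplitude} in $[-c,0]$.
\item[(P3)] If the derived restriction of a perfect complex to every fibre is
concentrated in degree $0$, then the complex is a flat sheaf
\cite[Tag 00MI]{Stacks}.
\item[(P4)] Over a Noetherian local ring of depth at least $c$, take a complex of
finite free modules in degrees $[-c,0]$. If its cohomology in negative degrees
has finite length, then that cohomology is zero. This is the acyclicity lemma
\cite[Lemme 1.8]{PS}.
\item[(P5)] A perfect complex on an open subset $U\subset X$ is isomorphic to the
restriction of a perfect complex on $X$ if and only if its class lies in the
image of $K_0(X)\ra K_0(U)$ \cite[Prop.~5.2.2]{TT}.
\end{itemize}

\subsection{Admissible sequences}
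\begin{defin}
A sequence $a_1,\dots,a_c\in H^0(X,\OO(m))$, with $m>0$, is \emph{admissible} of
degree $m$ if its zero scheme $W$ has relative codimension at least $c$.
\end{defin}

The fibres of $X$ are smooth, so such a sequence is regular on each fibre at the
points of $W$. Hence it is regular on $X$ at these points and $W$ is flat
\cite[11.3.8]{EGA}. In particular the Koszul complex resolves $\OO_W$, and for the
ideal sheaf $\fa$ of $W$ we have
\begin{equation}\label{powers}
\fa^j/\fa^{j+1}\cong \OO_W(-jm)^{\oplus\binom{j+c-1}{c-1}}.
\end{equation}
It follows that all the sheaves $\OO_X/\fa^j$ are flat.

\begin{lemma}\label{avoid}
Let $c\leq d$, and let $\II_1,\dots,\II_c$ be ideal sheaves such that $V(\II_i)$
has relative codimension at least $i$. Then, for some $m$, there is an admissible
sequence with $a_i\in H^0(X,\II_i(m))$.
\end{lemma}

\begin{proof}
We may allow the $a_i$ to have different positive degrees, and take powers at the
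end. Suppose $V=V(a_1,\dots,a_{i-1})$ has relative codimension at least $i-1$.
Every irreducible component of a fibre of $V$ has dimension $d-i+1\geq 1$, and so
is not contained in $V(\II_i)$. We need a section $a_i$ of a twist of $\II_i$
which vanishes on none of these components.

If $S$ is local, graded prime avoidance gives such a section for the closed
fibre. It works for all fibres, by semicontinuity of fibre dimension for proper
morphisms.

Now let $S$ be quasi-projective over an infinite field. Choose finite dimensional
spaces $G\subset H^0(X,\II_i(m_0))$ and $\Lambda\subset H^0(X,\OO(1))$, the first
generating $\II_i(m_0)$ and the second defining an immersion of $X$. Let
$\mathbb A$ be the affine space $G\otimes\operatorname{Sym}^\ell\Lambda$. Let $D$
be a component of a geometric fibre of $V$, with its reduced structure. There is
a $g\in G$ which is nonzero on $D$, and there are $x,y\in\Lambda$ whose ratio is
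a nonconstant rational function on $D$. The $\ell+1$ sections $gx^jy^{\ell-j}$ are
linearly independent on $D$. Thus the closed subset
\[
\{(s,a)\in S\times \mathbb A\mid \dim (V_s\cap V(a))\geq d-i+1\}
\]
has codimension at least $\ell+1$ in each fibre over $S$. For $\ell>\dim S$ it
does not dominate $\mathbb A$, and we take for $a_i$ a rational point outside its
image.
\end{proof}

\subsection{Elementary sheaves}
Fix an admissible sequence $a_1,\dots,a_c$ and put
\[
W_k=V(a_1^k,\dots,a_c^k),\qquad W=W_1,\qquad U=X\setminus W.
\]
Let $\jmath\colon U\ra X$ be the inclusion.

\begin{defin}
A sheaf is \emph{elementary} if it is a finite direct sum of sheaves of the form
$\OO_{W_k}(n)$, with $k\geq 1$ and $n\in\mathbb Z$.
\end{defin}

An elementary sheaf $E$ is flat. By self-duality of the Koszul complex,
$E^\vee=E^\ast[-c]$ for another elementary sheaf $E^\ast$.

The colimit of the dual Koszul complexes $\OO_{W_k}^\vee$ is the \v Cech complex
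computing local cohomology along $W$. Let $K$ be a bounded complex with
quasi-coherent cohomology such that $K|_U=0$. Then $K$ equals its local
cohomology along $W$. Since cohomology commutes with filtered colimits, we get
\begin{equation}\label{colim}
\Hom(P,K)=\varinjlim_k\Hom(P\otimes^{\mathbf L}\OO_{W_k},K)
\end{equation}
for every perfect complex $P$. The same holds on any open subset of $X$. The
next lemma is a form of approximation by perfect complexes, as in \cite{TT,LN}.

\begin{lemma}\label{gen}
Let $K$ be as above, and let $\mathscr G\subset\HH^i(K)$ be a coherent subsheaf.
There are an elementary sheaf $E$ and a morphism $E[-i]\ra K$ such that the image
of $E\ra\HH^i(K)$ contains $\mathscr G$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many affine open sets of the form $X_f$, with
$f\in H^0(X,\OO(n))$. A section $\sigma$ of $\mathscr G$ over $X_f$ is an element
of $H^i(X_f,K)$. By \eqref{colim} it lifts, for some $k$, to
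\[
H^i(X_f,\OO_{W_k}^\vee\otimes^{\mathbf L} K)
=\varinjlim_\ell H^i\bigl(X,\OO_{W_k}^\vee\otimes^{\mathbf L} K(\ell n)\bigr),
\]
where the transition maps are multiplication by $f$. We obtain a morphism
$\OO_{W_k}(-\ell n)[-i]\ra K$ whose image in $\HH^i(K)$ contains $\sigma$ over
$X_f$. Take the direct sum of these morphisms over a finite set of local
generators of $\mathscr G$.
\end{proof}

\section{Quotients and subschemes}\label{sec:main}

This section contains the proof of the main result.

\begin{teo}\label{thm:main}
Let $0<p<d$, and let $\CC\subset X$ be a closed subscheme of relative codimension
at least $p$. The following are equivalent.
\begin{itemize}
\item[(a)] $\CC$ has a flat model.
\item[(b)] There is a small closed subset $B\subset X$ such that $\CC\setminus B$
is flat and \eqref{crit} holds.
\end{itemize}
If $S$ is regular, they hold whenever $\CC$ is generically flat.
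\end{teo}

Set $c=p+1$, so that $2\leq c\leq d$. In the two propositions below we are given
an admissible sequence $a_1,\dots,a_c$, and we keep the notation $W$, $U$, $\jmath$.
We assume:
\begin{itemize}
\item[(H1)] the sections $a_1,\dots,a_p$ vanish on $\CC$;
\item[(H2)] $\CC\cap U$ is flat, and its nonempty fibres are Cohen--Macaulay of
pure codimension $p$;
\item[(H3)] the class $[\OO_{\CC\cap U}]\in K_0(U)$ comes from $K_0(X)$.
\end{itemize}

\subsection{Extension in a Quot scheme}

\begin{prop}\label{prop:quot}
Assume \textup{(H1)--(H3)}. There are an elementary sheaf $Q$, a flat coherent
sheaf $F$, and surjections
\[
\OO_X\oplus Q\overset{\rho}{\surj} F\overset{\lambda}{\surj}\OO_\CC,
\]
such that $\lambda\rho(r,q)=r|_\CC$ and $\lambda$ is an isomorphism over $U$.
\end{prop}

\begin{proof}
Let $\II$ be the ideal sheaf of $\CC$. By an \emph{approximation} we mean a
perfect complex $P$ on $X$ with a morphism $P\ra\II$ which is an isomorphism
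over $U$.

\medskip
\emph{Step 1: There is an approximation.}
The sheaf $\II|_U$ is perfect by (H2) and (P1), and its class extends by (H3).
By (P5) there is a perfect complex $P_0$ with $P_0|_U\cong\II|_U$. This
isomorphism corresponds to a morphism $P_0\ra R\jmath_\ast(\II|_U)$. The cone $K$
of $\II\ra R\jmath_\ast(\II|_U)$ vanishes on $U$. By \eqref{colim}, the
composition $P_0\ra K$ factors through $P_0\otimes^{\mathbf L}\OO_{W_k}$ for some
$k$. So it is zero on
\[
P=\fib(P_0\ra P_0\otimes^{\mathbf L}\OO_{W_k}).
\]
Therefore $P\ra R\jmath_\ast(\II|_U)$ lifts to $\II$, and $P$ is an approximation.

\medskip
\emph{Step 2: We may assume $\HH^j(P)=0$ for $j>0$.}
The complex $K=\cone(P\ra\II)$ is bounded, has coherent cohomology and vanishes
on $U$. Suppose its top nonzero cohomology is in degree $i\geq0$. Lemma \ref{gen}
gives a morphism $E[-i]\ra K$ which is onto on $\HH^i$. Its cone $K'$ has no
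cohomology in degrees $\geq i$. Put $P'=\fib(\II\ra K')$. The octahedral axiom
gives a triangle $P\ra P'\ra E[-i]$, so $P'$ is again an approximation. After
finitely many repetitions, $K$ has no cohomology in degrees $\geq0$. Then $P$ has
none in degrees $>0$.

\medskip
\emph{Step 3: We may assume $P$ has amplitude in $[-c,0]$.}
We first show that
\begin{equation}\label{vanish}
\HH^i\bigl(R\jmath_\ast((\II|_U)^\vee)\bigr)=0\qquad\text{for } i\geq c.
\end{equation}
Use the triangle $\OO_U\ra(\II|_U)^\vee\ra\OO_{\CC\cap U}^\vee[1]$. The set $U$ is
covered by the $c$ open sets $X_{a_i}$, which are affine over $X$, so
$R^i\jmath_\ast\OO_U=0$ for $i\geq c$. By (H2) and (P3), the complex
$\OO_{\CC\cap U}^\vee$ is a sheaf on $\CC\cap U$ placed in degree $p$. By (H1) we
have $\CC\cap U=\CC\cap X_{a_c}$, which is affine over $X$. Hence
$R\jmath_\ast\OO_{\CC\cap U}^\vee[1]$ is concentrated in degree $p-1$. This
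proves \eqref{vanish}.

Let $P$ be any approximation and let $i\geq c$. By \eqref{vanish}, the morphism
\[
\fib\bigl(P^\vee\ra R\jmath_\ast(P^\vee|_U)\bigr)\ra P^\vee
\]
is onto on $\HH^i$. Its source vanishes on $U$, and $\HH^i(P^\vee)$ is coherent.
So Lemma \ref{gen} gives a morphism $E[-i]\ra P^\vee$ which is onto on $\HH^i$.
Dualizing and writing $Q=E^\ast$, we obtain a morphism
\begin{equation}\label{kill}
\varphi\colon P\ra Q[i-c]\quad\text{such that}\quad
\HH^i(\varphi^\vee)\colon Q^\ast\ra\HH^i(P^\vee)\ \text{ is onto.}
\end{equation}

Now let $P$ be as in Step 2, and suppose the top nonzero cohomology of $P^\vee$
is in degree $i>c$. Then $P'=\fib\varphi$ maps to $P$ and is an approximation.
Its dual is the cone of $\varphi^\vee$, which has no cohomology in degrees
$\geq i$. Since $Q[i-c]$ lies in a negative degree, $P'$ still has no cohomology
in degrees $>0$. We repeat this and conclude by (P2).

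\medskip
\emph{Step 4: The sheaf $F$.}
Let $P$ be an approximation with amplitude in $[-c,0]$, and let
$\iota\colon P\ra\II\ra\OO_X$ be the composition. Take $\varphi\colon P\ra Q$ as
in \eqref{kill}, now with $i=c$. Define
\[
F=\cone\bigl((\iota,\varphi)\colon P\ra\OO_X\oplus Q\bigr).
\]
This is a perfect complex with no cohomology in positive degrees. Its dual is the
fibre of $\OO_X\oplus Q^\ast[-c]\ra P^\vee$. Both terms here have no cohomology
above degree $c$, and the morphism is onto on $\HH^c$. Hence $\HH^i(F^\vee)=0$ for
$i>c$, and $F$ has amplitude in $[-c,0]$.

Let $s\in S$ and let $F_s$ be the derived restriction of $F$ to $X_s$. As
$F|_U=\OO_{\CC\cap U}$ is flat, the cohomology of $F_s$ in negative degrees is
supported on $W_s$. Suppose it is nonzero, and localize at a generic point $\xi$
of its support. It then has finite length, while $\OO_{X_s,\xi}$ is regular of
dimension at least $c$. This contradicts (P4). By (P3), $F$ is a flat sheaf.

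Finally $\HH^1(P)=0$, so $F$ is the cokernel of $\HH^0(P)\ra\OO_X\oplus Q$. Since
$\iota$ factors through $\II$, the map $(r,q)\mapsto r|_\CC$ descends to $F$. This
is the required map $\lambda$.
\end{proof}

\subsection{Back to the Hilbert scheme}
The idea of the next proof is that the sheaves \eqref{powers} have unbounded rank
when $c\geq2$. So $Q$, however many generators it needs, is a subquotient
of $\OO_X$.

\begin{prop}\label{prop:hilb}
Let $Q$, $F$, $\rho$, $\lambda$ be as in Proposition \ref{prop:quot}. Choose $k$
such that the ideal $\fa$ of $W_k$ annihilates $Q$. For every $j\gg0$ there are
an admissible sequence of length $c$ and some degree $e$, with zero scheme $W'$,
and a closed subscheme $\ZZ\subset X$, such that:
\begin{itemize}
\item[(i)] $\CC\subset\ZZ$, with equality outside $W'$;
\item[(ii)] $\OO_\ZZ$ has a filtration with successive quotients
\[
F(-e),\qquad (\OO_X/\fa^j)(-e),\qquad \OO_{W'}.
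\]
\end{itemize}
In particular, $\ZZ$ is a flat model of $\CC$.
\end{prop}

\begin{proof}
Let $m$ be the degree of the sequence $a_1^k,\dots,a_c^k$. Choose finitely many
sections $\sigma_\mu$ generating $Q(j_0m)$, for some $j_0$, and finitely many
sections $f_\nu$ generating $\OO(m)$. For $j\geq j_0$, the products
$f_\nu^{j-j_0}\sigma_\mu$ generate $Q(jm)$, and their number does not depend on
$j$. The rank in \eqref{powers} is at least $j+1$. So for $j\gg0$ there is a
surjection
\[
\psi\colon\fa^j\surj\fa^j/\fa^{j+1}\surj Q.
\]

Let $\fb$ be the kernel of $\rho|_{\OO_X}\colon\OO_X\ra F$. It is contained in
$\II_\CC$ and equals $\II_\CC$ on $U$. Thus $V(\fb\,\fa^{j+1})$ is supported on
$\CC\cup W$, which has relative codimension at least $p$. By Lemma \ref{avoid}
there is an admissible sequence $g_1,\dots,g_p,h$ with
\[
g_1,\dots,g_p\in H^0(X,\fb\,\fa^{j+1}(e)),\qquad h\in H^0(X,\fa^{j+1}(e)).
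\]
Its zero scheme $W'$ contains $W$. By exactness of the Koszul complex, local
functions $r_1,\dots,r_{p-1},u,r$ satisfy
\begin{equation}\label{syz}
\sum_{i<p}r_ig_i+ug_p+rh=0\quad\Longrightarrow\quad u\in\fa^{j+1}
\ \text{ and }\ r\in\fb.
\end{equation}
Indeed $u$ then lies in the ideal of $g_1,\dots,g_{p-1},h$, and $r$ in the ideal
of $g_1,\dots,g_p$.

Consider the ideal sheaf
\[
\JJ=(g_1,\dots,g_{p-1},h)+g_p\,\fa^j.
\]
Multiplication by $g_p$ gives a sequence
\begin{equation}\label{seqJ}
0\ra(\OO_X/\fa^j)(-e)\ra\OO_X/\JJ\ra\OO_{W'}\ra0,
\end{equation}
which is exact on the left by \eqref{syz}. Define $\theta\colon\JJ(e)\ra F$ by
\[
\theta\Bigl(\sum_{i<p}r_ig_i+ug_p+rh\Bigr)=\rho\bigl(r,\psi(u)\bigr),
\qquad u\in\fa^j.
\]
It is well defined by \eqref{syz}, and it is onto because $\rho$ and $\psi$ are.
Let $\ZZ$ be the subscheme with ideal $\II_\ZZ=(\ker\theta)(-e)\subset\JJ$. Then
$\JJ/\II_\ZZ\cong F(-e)$, which together with \eqref{seqJ} proves (ii).

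The $g_i$ vanish on $\CC$. Hence, for every local section $x$ of $\JJ(e)$,
\begin{equation}\label{hx}
x|_\CC=h\cdot\lambda\theta(x).
\end{equation}
This shows $\II_\ZZ\subset\II_\CC$. Outside $W'$ we have $\JJ=\OO_X$, the map
$\lambda$ is an isomorphism, and $h$ has no zero on $\CC$. There \eqref{hx} gives
$\II_\ZZ=\II_\CC$. This proves (i).

The three sheaves in (ii) are flat and $W'$ is small, so $\ZZ$ is a flat model.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\ZZ$ is a flat model, then $\OO_\ZZ$ is perfect by (P1), and (b) holds.

Assume (b). Consider the points of $\CC\setminus B$ at which the fibre of $\CC$ is
Cohen--Macaulay of dimension $d-p$. By flatness they form an open subset of $\CC$
\cite[12.1.1]{EGA}. This subset contains the generic point of every
$(d-p)$-dimensional component of every fibre. So its complement in $\CC$ is
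small, and we add it to $B$. Apply Lemma \ref{avoid} to
\[
\II_1=\dots=\II_p=\II_\CC\II_B,\qquad \II_{p+1}=\II_B.
\]
The zero scheme of the resulting sequence contains $B$, and (H1)--(H3) hold.
Propositions \ref{prop:quot} and \ref{prop:hilb} give (a).

If $S$ is regular then so is $X$. In this case $\OO_\CC$ is itself perfect, and
\eqref{crit} is automatic.
\end{proof}

\section{Cycles and flat families}\label{sec:cycles}

Let $Y$ be a smooth projective variety of dimension $d$, let $S$ be a smooth
connected quasi-projective variety, and put $X=Y\times S$. Fix $0\leq r<d$. A
\emph{family of $r$-cycles} is an effective cycle $\gamma=\sum m_i[V_i]$ on $X$
such that each $V_i$ maps onto $S$ with all fibres of dimension $r$. Such families
correspond to morphisms from $S$ to the Chow variety \cite[\S\,I.3]{Kol1}.

For a closed point $s$, the cycle $\gamma_s$ is the intersection of $\gamma$ with
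$Y\times\{s\}$ \cite[\S\S\,7.1, 10.1]{Ful}. Its coefficient at a generic point
$\eta$ of its support is the sum of Samuel multiplicities
\begin{equation}\label{mult}
\sum_{V_i\ni\eta}m_i\,e(\fm_s;\OO_{V_i,\eta}).
\end{equation}
We say that $\gamma$ \emph{lifts to the Hilbert scheme} if it is the cycle of a
flat closed subscheme $\ZZ\subset X$ with fibres of dimension at most $r$, the
cycle being taken in dimension $r+\dim S$. Then $\gamma_s$ is the $r$-cycle of
$\ZZ_s$ for every $s$, because regular parameters at $s$ form a regular sequence
on $\OO_\ZZ$.

\begin{teo}\label{thm:cycles}
Let $\gamma$ be a family of $r$-cycles on $Y$ parametrized by $S$.
\begin{itemize}
\item[(i)] If all the cycles $\gamma_s$ are reduced, then $\gamma$ lifts to the
Hilbert scheme.
\item[(ii)] In general, there are flat families $W,W'\subset X$ of
$r$-dimensional complete intersections, and an integer $N\geq0$, such that
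$\gamma+N[W]+[W']$ lifts to the Hilbert scheme.
\end{itemize}
\end{teo}

\begin{proof}
If $r=d-1$, every family of $r$-cycles is a relative Cartier divisor, and both
statements are clear. So let $r\leq d-2$.

(i) All the $m_i$ equal $1$. Let $\CC$ be the reduced union of the $V_i$, and let
$\eta$ be a generic point of a closed fibre $\CC_s$. Since \eqref{mult} equals
$1$, only one $V_i$ passes through $\eta$, and the ring $\OO_{\CC,\eta}$ has
multiplicity one. A local ring of a variety which has multiplicity one is regular
\cite[Thm.~40.6]{Nag}. Regular parameters at $s$ form a system of parameters in
$\OO_{\CC,\eta}$, hence a regular sequence. So $\CC$ is flat at $\eta$.

The non-flat locus of $\CC$ therefore has fibres of dimension less than $r$ over
closed points, and hence over all points. If $r=0$ it is empty. Otherwise Theorem
\ref{thm:main} applies with $p=d-r$, and a flat model of $\CC$ has cycle $\gamma$.

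(ii) Choose an ideal of colength $m_i$ in the local ring of $X$ at each $V_i$.
Taking closures, we get a subscheme $\CC$ supported on $\bigcup V_i$ with cycle
$\gamma$. Put $c=d-r$ and $p=c-1$. By Lemma \ref{avoid} there is an admissible
sequence $a_1,\dots,a_c$ vanishing on $\CC$. Then $\CC\cap U$ is empty, so
(H1)--(H3) hold.

Run the proof of Proposition \ref{prop:quot} from the approximation $P=\II_\CC$,
which is perfect and needs no change in Step 2. To a bounded complex with
coherent cohomology supported on $W$, attach the alternating sum of the
codimension $c$ cycles of its cohomology sheaves. At the start, the cycle of
$\cone(P\ra\OO_X)$ is $\gamma$. Each operation in Steps 3 and 4 changes this
complex by a shift of an elementary sheaf. Since $[W_k]=k^c[W]$, the cycle of $F$
is $\gamma+N_0[W]$ for some $N_0\in\mathbb Z$. By Proposition \ref{prop:hilb}(ii)
and \eqref{powers}, the flat subscheme $\ZZ$ is supported on $W'$ and has cycle
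\[
\gamma+\left(N_0+k^c\binom{j+c-1}{c}\right)[W]+[W'].
\]
The coefficient of $[W]$ is positive for $j\gg0$.
\end{proof}

\begin{rem}
The complete intersections in (ii) cannot be omitted. Consider the zero-cycles
$[s]+[-s]$ on $\mathbb A^2\subset\mathbb P^2$, for $s\in\mathbb A^2$. They do not
lift to $\Hilb^2\mathbb P^2$, since the limit at the origin depends on the
direction of approach.
\end{rem}

\section{Curves, points and residues}\label{sec:res}

We now make the criterion \eqref{crit} explicit in the setting of \cite{Ric1}.
Let $Y$ be a smooth projective threefold, $C\subset Y$ a reduced curve, and
$\Sigma\subset C$ a finite set of closed points. Let $(A,\fn)$ be a local Artinian
$\mathbb C$-algebra with residue field $\mathbb C$. A subscript $A$ denotes base
change from $\mathbb C$ to $A$. We fix a flat deformation
\[
\CC^\circ\subset(Y\setminus\Sigma)_A
\]
of $C\setminus\Sigma$. If it extends to a flat closed subscheme $\ZZ\subset Y_A$,
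the closed fibre of $\ZZ$ is a point of $Q^n_C$ for some $n$.

\subsection{The residue}
For a $\mathbb C$-algebra $T$, put
\[
\Omega_A(T)=\ker\bigl(\Omega^1_{T_A/\mathbb Q}\ra\Omega^1_{T/\mathbb Q}\bigr)
\big/\,d(T\otimes\fn).
\]
Write $K_q(T_A)=K_q(T)\oplus\widetilde K_q(T)$, in the nonconnective $K$-theory of
\cite{TT}. Since $\fn$ is nilpotent, there are functorial isomorphisms
\begin{equation}\label{relK}
\widetilde K_q(T)=0\quad(q\leq0),\qquad \widetilde K_1(T)\cong T\otimes\fn,\qquad
\widetilde K_2(T)\cong\Omega_A(T).
\end{equation}
The second is the logarithm. The third is the theorem of Bloch and
Maazen--Stienstra \cite{Blo,MS}. It sends the symbol $\{u,b\}$, for
$u\in1+T\otimes\fn$ and $b\in T_A^\times$, to $\log(u)\dlog b$.

Let $x\in\Sigma$ and let $(R,\fm)$ be the local ring of $Y$ at $x$. Choose a system
of parameters $f,g,t$ of $R$ such that $f,g$ lie in the ideal of $C$ and generate
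it at the generic points of $C$ in $\Spec R$. The scheme
$\Gamma=V(f,g)\subset\Spec R_t$ is Artinian. It is the disjoint union of these
generic points and a residual part. Deform the former by $\CC^\circ$ and the
latter trivially. The result is a flat deformation $\widetilde\Gamma$ of $\Gamma$,
so its ideal is generated by lifts
\[
\tilde f,\tilde g\in(R_t)_A
\]
of $f$ and $g$.

\begin{defin}
The \emph{residue} $\res_x\CC^\circ$ is the class of the form
\[
\log(\tilde f/f)\dlog\tilde g-\log(\tilde g/g)\dlog f
\]
in the group
\[
\mathsf H_x=\coker\bigl(\Omega_A(R_{fg})\oplus\Omega_A(R_{ft})\oplus
\Omega_A(R_{gt})\ra\Omega_A(R_{fgt})\bigr).
\]
\end{defin}

The proof below shows that its vanishing does not depend on the choices.

\begin{teo}\label{thm:res}
The deformation $\CC^\circ$ extends to a flat closed subscheme of $Y_A$ if and only
if $\res_x\CC^\circ=0$ for all $x\in\Sigma$.
\end{teo}

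\begin{proof}
We use the localization theorem \cite[Thm.~7.4]{TT}: for closed subsets $D,D'$ of a
Noetherian scheme $V$, there is a fibre sequence
\begin{equation}\label{loc}
K(V\text{ on }D\cap D')\ra K(V\text{ on }D)\ra K(V\setminus D'\text{ on }D\setminus D').
\end{equation}
We also use excision \cite[Thm.~7.1]{TT}: $K$-theory with supports is unchanged by
a flat pullback which is an isomorphism over the support.

\medskip
\emph{Step 1: Reduction to a local class.}
We have an exact sequence
\[
K_0(Y_A)\ra K_0\bigl((Y\setminus\Sigma)_A\bigr)\ra
\bigoplus_{x\in\Sigma}K_{-1}\bigl((\OO_{Y,x})_A\text{ on }x\bigr).
\]
Let $(\kappa_x)$ be the image of $[\OO_{\CC^\circ}]$. If $\CC^\circ$ extends flatly,
all $\kappa_x$ vanish by (P1). Conversely, suppose they vanish. Apply Theorem
\ref{thm:main} to the closure of $\CC^\circ$, with $S=\Spec A$ and $p=2$. We get a
flat subscheme $\ZZ'\subset Y_A$ which equals $\CC^\circ$ outside a finite set
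$\Sigma'\supset\Sigma$. Glue $\ZZ'$ on $Y\setminus(\Sigma'\setminus\Sigma)$ to
$\CC^\circ$ on $Y\setminus\Sigma$ to obtain a flat extension. It remains to compare
$\kappa_x$ with $\res_x\CC^\circ$.

\medskip
\emph{Step 2: The group.}
By three applications of \eqref{loc}, the spectrum $K(R_A\text{ on }\fm)$ is the
total fibre of the cube of spectra $K((R_J)_A)$. Here $J$ runs over the subsets of
$\{f,g,t\}$, and $R_J$ is obtained by inverting the elements of $J$. The cube of
the $K(R_J)$ is a direct summand. It contributes nothing in degree $-1$, because
$R$ is regular. The complementary summand gives a spectral sequence with
\[
E_1^{i,q}=\bigoplus_{|J|=i}\widetilde K_q(R_J),\qquad
d_r\colon E_r^{i,q}\ra E_r^{i+r,\,q+r-1},
\]
in which $E^{i,q}$ contributes to $K_{q-i}(R_A\text{ on }\fm)$.

By \eqref{relK} the rows $q\leq0$ vanish, and $E_2^{i,1}=H^i_\fm(R)\otimes\fn$, which
is zero for $i\leq2$. So the only term of total degree $-1$ is
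$E_2^{3,2}=\mathsf H_x$, and no further differential meets it. The edge map
\[
\partial\colon K_2((R_{fgt})_A)\ra K_{-1}(R_A\text{ on }\fm)
\]
therefore kills $K_2(R_{fgt})$ and induces an isomorphism
$\mathsf H_x\cong K_{-1}(R_A\text{ on }\fm)$.

\medskip
\emph{Step 3: The class.}
Up to sign, $\partial$ is the composition of the three boundary maps
\[
K_2((R_{fgt})_A)\ra K_1\bigl((R_{gt})_A\text{ on }V(f)\bigr)\ra
K_0\bigl((R_t)_A\text{ on }\Gamma\bigr)\ra K_{-1}(R_A\text{ on }\fm).
\]
The boundary of an inverted function is the class of its Koszul complex, and
boundary maps are compatible with tensor products. So the first two maps act, up
to sign, by
\[
\{\tilde f,\tilde g\}\longmapsto[\Kos(\tilde f)]\cdot\tilde g\longmapsto
[\Kos(\tilde f,\tilde g)]=[\OO_{\widetilde\Gamma}].
\]
The residual part of $\widetilde\Gamma$ is a trivial deformation. It extends flatly
across $\fm$, so the third map kills its class. The other part is $\CC^\circ$.
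Hence $\partial\{\tilde f,\tilde g\}=\pm\kappa_x$. Finally, in additive notation,
\[
\{\tilde f,\tilde g\}=\{f,g\}+\{\tilde f/f,\tilde g\}-\{\tilde g/g,f\}.
\]
So the isomorphism of Step 2 sends $\res_x\CC^\circ$ to $\pm\kappa_x$.
\end{proof}

\subsection{First order deformations}
Let $A=\mathbb C[\varepsilon]/\varepsilon^2$. Then $\omega\mapsto\varepsilon\omega$
identifies $\Omega^1_{T/\mathbb Q}$ with $\Omega_A(T)$, and so
\[
\mathsf H_x=H^3_\fm(\Omega^1_{R/\mathbb Q}).
\]
The deformation $\CC^\circ$ determines a \emph{rational normal field} $v$, that is,
a section of the normal sheaf of $C$ at its generic points. We have
$\tilde f=f+\varepsilon v(f)$ and $\tilde g=g+\varepsilon v(g)$ there, modulo
$\varepsilon\II_C$. The residue becomes, up to an overall sign,
\begin{equation}\label{first}
\res_xv=\sum_\eta\partial_{\eta,x}
\begin{bmatrix}v(f)\,dg-v(g)\,df\\ f,\ g\end{bmatrix}.
\end{equation}
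Here $\eta$ runs over the generic points of $C$ specializing to $x$, the bracket is
a generalized fraction in $H^2_\eta(\Omega^1_{Y/\mathbb Q})$, and $\partial_{\eta,x}$
is the Cousin differential. Modulo $\II_C$, the numerator is alternating and
bilinear in $f,g\in\II_C/\II_C^2$. By the transformation law for generalized
fractions, each summand may thus be computed with any pair of generators of
$\II_C$ at $\eta$.

At a smooth point of $C$, take $f,g,t$ to be local coordinates. Then \eqref{first}
vanishes exactly when $v$ has no pole, in agreement with \cite{Ric2}.

For $Z\in Q^n_C$ there is an exact sequence
\[
0\ra\Hom(\II_Z,\II_C/\II_Z)\ra\Hom(\II_Z,\OO_Z)\ra\Hom(\II_Z,\OO_C).
\]
Its first two terms are $T_ZQ^n_C$ and $T_Z\Hilb Y$. The third embeds in the space
of rational normal fields, as $C$ is reduced. Theorem \ref{thm:res} now describes
all the directions in which one can leave the Quot schemes.

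\begin{cor}\label{cor:normal}
As $n$ and $Z\in Q^n_C$ vary, the union of the normal spaces
\[
T_Z\Hilb Y\,/\,T_ZQ^n_C
\]
is the space of rational normal fields $v$ on $C$ with $\res_xv=0$ at every closed
point $x\in C$.
\end{cor}

\begin{proof}
Suppose the residues of $v$ vanish. Apply Theorem \ref{thm:res} with $\Sigma$ the
set of singular points of $C$ and poles of $v$. Conversely, suppose $v$ comes from
a first order deformation of $Z$. Discard the connected components of $Z$ which are
disjoint from $C$. Then apply the theorem with any $\Sigma$ containing $x$ and the
support of $\II_C/\II_Z$.
\end{proof}

\subsection{Five lines}\label{sec:lines}
Call a rational normal field \emph{realizable} if it lies in the space of Corollary
\ref{cor:normal}. Let $x,y,z$ be coordinates on $\mathbb A^3\subset\mathbb P^3$. Let
$C$ be the union of the closures of the five distinct lines
\[
f_i=x-\alpha_iz=0,\qquad g_i=y-\beta_iz=0,
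\]
where the pairs $(\alpha_i,\beta_i)$ are
\[
(0,0),\quad(1,0),\quad(0,1),\quad(1,1),\quad(\alpha,\beta).
\]
For $a_i,b_i\in\mathbb C$, consider the rational normal field given on the $i$-th
line by
\[
v(f_i)=a_i/z^2,\qquad v(g_i)=b_i/z^2.
\]
It is regular away from the origin, including at infinity. Put
\[
p_i=(\alpha_i,\beta_i,1)\in\mathbb C^3,\qquad
\xi_i=-b_i\,dx+a_i\,dy+(b_i\alpha_i-a_i\beta_i)\,dz.
\]
As $(a_i,b_i)$ varies, $\xi_i$ runs through the annihilator $p_i^\perp$. Let
$\mathsf V$ be the space of those fields $v$ for which
\begin{equation}\label{geom}
\sum_{i=1}^5p_i\otimes\xi_i=0.
\end{equation}
The map $\bigoplus_{i\leq4}p_i\otimes p_i^\perp\ra\mathfrak{sl}_3$ is an
isomorphism. Indeed both sides have dimension $8$, and the dual map is injective
because a matrix with eigenvectors $p_1,\dots,p_4$ is scalar. Hence $\mathsf V$ is
two-dimensional, with coordinates $(a_5,b_5)$.

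\begin{prop}\label{prop:lines}
A field $v\in\mathsf V$ is realizable if and only if
\[
a_5\,d\beta=b_5\,d\alpha\quad\text{in }\Omega^1_{\mathbb C/\mathbb Q}.
\]
The realizable fields thus form a subspace of $\mathsf V$ of dimension
$2-\trdeg_{\mathbb Q}\mathbb Q(\alpha,\beta)$.
\end{prop}

\begin{proof}
Only the residue at the origin can be nonzero. Differentiating over $\mathbb Q$, we
find
\[
v(f_i)\,dg_i-v(g_i)\,df_i=z^{-2}\xi_i-z^{-1}(a_i\,d\beta_i-b_i\,d\alpha_i).
\]
We have
\[
H^3_\fm(\Omega^1_{R/\mathbb Q})=H^3_\fm(R)\otimes_{\mathbb C}
\bigl(\langle dx,dy,dz\rangle\oplus\Omega^1_{\mathbb C/\mathbb Q}\bigr).
\]
The Grothendieck residue with respect to $dx\wedge dy\wedge dz$ embeds $H^3_\fm(R)$
in the linear dual of $R$. The coordinates $f_i,g_i,z$ have Jacobian $1$. So the
class of $1/(f_ig_iz^{k+1})$ is the functional which evaluates at $p_i$ the degree
$k$ part of a function. The terms of \eqref{first} with $k=1$ add up to the left
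side of \eqref{geom}, which is zero. Those with $k=0$ add up to evaluation at the
origin times
\[
-\sum_i(a_i\,d\beta_i-b_i\,d\alpha_i)=b_5\,d\alpha-a_5\,d\beta,
\]
since the first four lines are defined over $\mathbb Q$. This proves the criterion.
The span of $d\alpha,d\beta$ in $\Omega^1_{\mathbb C/\mathbb Q}$ has dimension
$\trdeg_{\mathbb Q}\mathbb Q(\alpha,\beta)$, which gives the last claim.
\end{proof}

\begin{cor}
Let $v_{\alpha,\beta}\in\mathsf V$ be the field with $(a_5,b_5)=(1,0)$. Whenever
$\alpha$ and $\beta$ are algebraic, it is induced by a first order deformation of a
point of $Q^n_C$, for some $n$. The least such $n$ is unbounded as $(\alpha,\beta)$
varies in $\overline{\mathbb Q}{}^2$.
\end{cor}

\begin{proof}
The first claim is Proposition \ref{prop:lines}. Fix $n$. The first order
deformations of subschemes with the corresponding Hilbert polynomial form a scheme
of finite type. The condition that such a deformation agrees, outside the origin,
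with the one defined by $v_{\alpha,\beta}$ is constructible. By Chevalley's theorem,
the pairs $(\alpha,\beta)$ for which $n$ points suffice form a constructible set.
If the least $n$ were bounded, a finite union of these sets would be dense in
$\mathbb A^2$, and would contain a nonempty open set. It would then contain a pair
with $\beta$ transcendental, contradicting Proposition \ref{prop:lines}.
\end{proof}

The obstruction \eqref{crit} vanishes over regular bases and can be nonzero over
the dual numbers. We do not know what happens over mildly singular varieties.

\begin{question}
Let $S$ be a variety with rational singularities. Does every generically flat
family of curves over $S$ have a flat model, at least locally on $S$?
\end{question}

\begin{thebibliography}{Stacks}

\bibitem[Blo]{Blo} S.~Bloch, \emph{$K_2$ of Artinian $\mathbb Q$-algebras, with
application to algebraic cycles}, Comm. Algebra \textbf{3} (1975), 405--428.

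\bibitem[DHY]{DHY} B.~Dribus, J.~W.~Hoffman and S.~Yang, \emph{Tangents to Chow
groups: on a question of Green--Griffiths}, Boll. Unione Mat. Ital. \textbf{11}
(2018).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[FH]{FH} H.-B.~Foxby and E.~B.~Halvorsen, \emph{Grothendieck groups for
categories of complexes}, J. K-Theory \textbf{3} (2009), 165--203.

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GG]{GG} M.~Green and P.~Griffiths, \emph{On the tangent space to the space
of algebraic cycles on a smooth algebraic variety}, Ann. of Math. Stud., vol.~157,
Princeton University Press, 2005.

\bibitem[Hir]{Hir} H.~Hironaka, \emph{Flattening theorem in complex-analytic
geometry}, Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[Kol1]{Kol1} J.~Koll\'ar, \emph{Rational curves on algebraic varieties},
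Springer, 1996.

\bibitem[Kol2]{Kol2} J.~Koll\'ar, \emph{Families of divisors}, arXiv:1910.00937.

\bibitem[LN]{LN} J.~Lipman and A.~Neeman, \emph{Quasi-perfect scheme-maps and
boundedness of the twisted inverse image functor}, Illinois J. Math. \textbf{51}
(2007), 209--236.

\bibitem[MS]{MS} H.~Maazen and J.~Stienstra, \emph{A presentation for $K_2$ of split
radical pairs}, J. Pure Appl. Algebra \textbf{10} (1977/78), 271--294.

\bibitem[Nag]{Nag} M.~Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[PS]{PS} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973).

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Ric1]{Ric1} A.~T.~Ricolfi, \emph{Local contributions to Donaldson--Thomas
invariants}, arXiv:1610.08403.

\bibitem[Ric2]{Ric2} A.~T.~Ricolfi, \emph{The DT/PT correspondence for smooth
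curves}, Math. Z. \textbf{290} (2018), arXiv:1708.07812.

\bibitem[RS]{RS} P.~Roberts and V.~Srinivas, \emph{Modules of finite length and
finite projective dimension}, Invent. Math. \textbf{151} (2003), 1--27.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[TT]{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of
schemes and of derived categories}, The Grothendieck Festschrift III, Progr. Math.,
vol.~88, Birkh\"auser, 1990, pp.~247--435.

\bibitem[Yang]{Yang} S.~Yang, \emph{$K$-theory, local cohomology and tangent spaces
to Hilbert schemes}, arXiv:1604.02629.

\end{thebibliography}

\end{document}
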